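\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{corol}[theor]{Corollary}
\newtheorem{propo}[theor]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sq}{\mathcal{S}}
\newcommand{\aver}[1]{-\hskip-0.46cm\int_{#1}}

\begin{document}
\allowdisplaybreaks

\title[Riesz transforms and weights]{Weighted norm inequalities for Riesz transforms on arbitrary complete manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the weighted Riesz transform estimates of Auscher and Martell to every complete non-compact manifold. The weights are described by intrinsic maximal operators. With the usual Muckenhoupt classes, doubling and an elliptic mean value inequality suffice, while doubling alone does not. Under doubling and Gaussian upper bounds we also show, without Poincar\'e inequalities, that the Riesz transform and the gradient of the heat semigroup have the same critical exponent.
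\end{abstract}

\maketitle

\section{Introduction and main results}

The Euclidean Riesz transforms and the Hardy--Littlewood maximal operator satisfy weighted $L^p$ inequalities for the same weights, those of Muckenhoupt. On a manifold, Auscher and Martell \cite{AM4} proved weighted inequalities under the hypotheses of the unweighted theorem of Coulhon and Duong \cite{CD}: volume doubling and Gaussian upper bounds. Sharp constants in that setting were found in \cite{BFP}, and dimension-free bounds under non-negative curvature in \cite{Da,DPS}.

The unweighted theory has recently changed. Adapting an obstacle method of Ouyang, Spector and Stockdale \cite{OSS}, Chen, Jiang, Li and Li \cite{CJLL} proved the weak type $(1,1)$ on every complete manifold. See \cite{CDLY} for progress when $p>2$. Our first aim is a weighted theory in the same generality. Our second is to identify the exponent at which the estimates of \cite{AM4} stop.

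Throughout, $M$ is a complete, connected, non-compact Riemannian manifold with distance $d$, volume $\mu$ and non-negative Laplacian $\Delta$. We write
$$
\Lambda=\Delta^{1/2},\qquad H_t=e^{-t\Delta},\qquad P_y=e^{-y\Lambda},\qquad \T=\nabla\Delta^{-1/2},
$$
with $\T=0$ on $\ker\Delta$. A weight is a measurable function with $0<w<\infty$ a.e. Estimates for $\T$ are stated for real $f\in L^\infty_c$, that is, bounded with compact support. Let $V(x,r)=\mu(B(x,r))$, let $p_t$ be the heat kernel, and let $M_\mu$ be the uncentered Hardy--Littlewood maximal operator. The two classical hypotheses are
\begin{gather}
V(x,2r)\le C\,V(x,r),\tag{D}\\
p_t(x,y)\le C\,V(x,\sqrt t)^{-1}e^{-c\,d(x,y)^2/t}.\tag{UE}
\end{gather}
Let $q_+\ge2$ be the supremum of the $q$ for which $\T$ is bounded on $L^q(\mu)$. By \cite{CJLL} and interpolation, $\T$ is bounded on $L^q(\mu)$ for all $1<q<q_+$.

\begin{theor}[\cite{AM4}]\label{th:AM}
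Assume {\rm(D)} and {\rm(UE)}. Let $1\le p<q_+$ and $w\in A_p\cap RH_{(q_+/p)'}$. Then $\T$ is bounded on $L^p(w)$ if $p>1$, and is of weak type $(1,1)$ with respect to $w\,d\mu$ if $p=1$.
\end{theor}

To do without (D) and (UE) we replace averages over balls by intrinsic ones. For a relatively compact open set $\Omega$, let $G_\Omega$ be the inverse of the Dirichlet Laplacian. Put
$$
\M_Gf(x)=\sup_{\Omega\ni x}\frac{G_\Omega|f|(x)}{G_\Omega1(x)},
\qquad\qquad
\M_Pf(x)=\sup_{y>0}P_y|f|(x).
$$
Given a maximal operator $\M$ and $1<q\le\infty$, let $\W_w(\M,q)$ be the set of $p\in[1,q)$ with the following property: for $\sigma=(q/p)'$ and $r=1+\sigma(p-1)$,
\begin{equation}\label{eq:class}
\text{$\M$ is of weak type $(r,r)$ with respect to $w^s\,d\mu$ for some $s>\sigma$.}
\end{equation}
If (D) holds and $\M=M_\mu$, Muckenhoupt's theorem and the reverse H\"older inequality show that \eqref{eq:class} means $w^\sigma\in A_r$. This is the same as $w\in A_p\cap RH_\sigma$ (see \cite[Section 2]{AM1}). Thus Theorem \ref{th:AM} concerns $p\in\W_w(M_\mu,q_+)$.

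\begin{theor}\label{th:main}
Let $M$ be any complete, connected, non-compact Riemannian manifold, let $w$ be a weight, and let $p\in\W_w(\M_G,q_+)\cup\W_w(\M_P,2)$.
\begin{itemize}
\item[(i)] If $p>1$, then $\|\T f\|_{L^p(w)}\le C\,\|f\|_{L^p(w)}$.
\item[(ii)] If $p=1$, then $\|\T f\|_{L^{1,\infty}(w)}\le C\,\|f\|_{L^1(w)}$.
\end{itemize}
For $p\in\W_w(\M_P,2)$, the constant depends only on $p$, $s$ and the weak type bound in \eqref{eq:class}.
\end{theor}

To return to the usual classes, consider the mean value inequality
\begin{equation}
\operatorname*{ess\,sup}_Bh\le C\,\aver{2B}h\,d\mu\quad\text{for all balls $B$ and all subharmonic $h\ge0$ on $2B$.}\tag{MV}
\end{equation}
It follows from (D) and (UE), through the relative Faber--Krahn inequality and Moser iteration \cite{G,LW}. It also holds in non-Gaussian situations \cite{GHH}.

\begin{corol}\label{cor:MV}
Under {\rm(D)} and {\rm(MV)} one has $\M_Gf\le C\,M_\mu f$. Hence Theorem \ref{th:AM} remains true with {\rm(MV)} in place of {\rm(UE)}.
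\end{corol}

In particular Theorem \ref{th:main} contains Theorem \ref{th:AM}. One cannot simply delete (UE) from the latter. In Section \ref{sec:counter} we construct a doubling manifold and a weight in $A_1\cap\bigcap_{s<\infty}RH_s$ for which $\T$ is not of weak type $(p,p)$ for any $p$.

We turn to the range of exponents. For $w\in A_\infty$ let $r_w=\inf\{p>1:w\in A_p\}$. Let $\tilde q_+(w)$ be the supremum of the $q>r_w$ such that
\begin{equation}\label{eq:G}
\|\nabla H_tf\|_{L^q(w)}\le C\,t^{-1/2}\|f\|_{L^q(w)},\qquad t>0,
\end{equation}
and let $\tilde q_+=\tilde q_+(1)$. The equality $q_+=\tilde q_+$ is known under (D) and the $L^2$ Poincar\'e inequality \cite{ACDH,CJKS}. Jiang \cite{J} compared the two estimates under further geometric conditions, with the Poincar\'e inequality assumed only outside a compact set. Whether (D) and (UE) suffice is left open in \cite[Section 3]{AM4}. They do.

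\begin{theor}\label{th:range}
Assume {\rm(D)} and {\rm(UE)}. Let $w\in A_\infty$ satisfy $\tilde q_+(w)>2r_w$. Then $\T$ is bounded on $L^p(w)$ for $r_w<p<\tilde q_+(w)$, and unbounded for $p>\tilde q_+(w)$. In particular, $q_+=\tilde q_+$ on every such manifold.
\end{theor}

For these weights the upper endpoint is thus determined exactly, and it can exceed $q_+$ (Section \ref{sec:sum}). We do not treat the weights with $\tilde q_+(w)\le2r_w$, we do not decide whether $q_+=\tilde q_+$ on all manifolds, and we do not seek the sharp dependence on the weight.

Applications come first. The two theorems are then proved independently, and a last section deals with commutators.

\section{Applications}

\subsection{Heat Muckenhoupt weights}
Conditions of the following kind go back to \cite{PV}. Let $M$ be arbitrary, let $1<p<2$, and suppose that
\begin{equation}\label{eq:heat}
\sup_{t>0,\ x\in M}\big(H_tw^a(x)\big)^{1/a}\big(H_tw^{-b}(x)\big)^{1/b}<\infty
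\end{equation}
for some $a>(2/p)'$ and $b>1/(p-1)$. \emph{Then $\T$ is bounded on $L^p(w)$, with a constant depending only on $p,a,b$ and this supremum.}

We verify \eqref{eq:class} for $\M_P$ by combining Rota's argument \cite{St} with the weighted Doob inequality. By Jensen's inequality we may decrease $a$, keeping $a>(2/p)'$, so that $r_0=1+a/b$ is smaller than $r=1+(2/p)'(p-1)$. With $W=w^a$, H\"older's inequality gives
$$
(H_t|f|)^{r_0}\,H_tW\le C\,H_t(|f|^{r_0}W).
$$
Let $X$ be the diffusion generated by $-\Delta$, and let $\EE=\int\EE_x\,d\mu(x)$. By symmetry, $\EE[g(X_0)1_A]=\EE[H_tg(X_t)1_A]$ whenever $g\ge0$ and $A$ is an event which depends on $(X_s)_{s\ge t}$ and on which $X$ is alive at time $t$.

Take finitely many times $t_i$ and set $Y=\max_iH_{t_i}|f|(X_{t_i})$, functions being $0$ after explosion. Splitting $\{Y>\lambda\}$ according to the last time at which $\lambda$ is exceeded, we get
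$$
\lambda^{r_0}\,\EE[W(X_0)1_{\{Y>\lambda\}}]\le C\int|f|^{r_0}W\,d\mu .
$$
Interpolation with $L^\infty$ yields $\EE[W(X_0)Y^r]\le C\int|f|^rW\,d\mu$. Since $H_{2t_i}|f|(x)\le\EE_xY$, the operator $\sup_tH_t|f|$ is bounded on $L^r(W)$. It dominates $\M_Pf$ by subordination.

\subsection{Superharmonic weights}
Let $M$ be arbitrary and let $v>0$ be smooth with $\Delta v\ge0$. By Lemma \ref{lem:obstacle} below, $\M_G$ is of weak type $(1,1)$ with respect to $v\,d\mu$. It is also bounded on $L^\infty$. Hence $\T$ is bounded on $L^p(v^\alpha)$ for $1<p<q_+$ and $0<\alpha<1-p/q_+$. It is of weak type $(1,1)$ with respect to $v^\alpha d\mu$ for $0<\alpha<1-1/q_+$.

\subsection{Sub-Gaussian manifolds}
Suppose that (D) holds and that
$$
p_t(x,y)\le C\,V(x,\varrho(t))^{-1}e^{-c\,d(x,y)/\varrho(t)}
$$
for some positive function $\varrho$. Then $\M_Pf\le CM_\mu f$, so the conclusions of Theorem \ref{th:AM} hold with $2$ in place of $q_+$. This covers the fractal-like manifolds of \cite{CCFR}, on which (UE) fails. For the Vicsek manifolds considered there, $q_+=2$.

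\subsection{Two Euclidean ends}\label{sec:sum}
The connected sum $\RR^n\#\RR^n$, $n\ge3$, satisfies (D) and (UE), and $q_+=n$ \cite{CD,CCH}. Fix a point $o$. Let $\langle x\rangle=1+d(o,x)$ and $w=\langle x\rangle^\alpha$ with $\alpha>0$, so that $r_w=1+\alpha/n$. Interior parabolic estimates on balls of radius $c\min(\sqrt t,\langle x\rangle)$, together with (UE), give
$$
\sqrt t\,|\nabla H_tf(x)|\lesssim M_\mu f(x)+1_{\{\langle x\rangle\le\sqrt t\}}\,\frac{\sqrt t}{\langle x\rangle}\,\inf_{B(o,\sqrt t)}M_\mu f.
$$
This implies \eqref{eq:G} for $r_w<q<n+\alpha$, and $n+\alpha>2r_w$. By Theorem \ref{th:range}, $\T$ is bounded on $L^p(w)$ for $1+\alpha/n<p<n+\alpha$. Theorem \ref{th:AM} stops at $p=n$, and gives nothing when $\alpha\ge n(n-1)$.

\subsection{Doubling alone is not enough}\label{sec:counter}
Let $T=\RR\times(\RR/\mathbb Z)^2$ be flat, let $a=(0,0)$ and $b=(\frac12,\frac12)$, and take copies $T_j$ of $T$, $j\ge1$. For each $j\ge1$ and $m\in\mathbb Z$, remove the balls of radius $\varepsilon_j=2^{-j-3}$ about $(m,a)\in T_j$ and $(m,b)\in T_{j+1}$. Join the two spheres by a fixed neck scaled by $\varepsilon_j$. The resulting manifold $M$ is complete and quasi-isometric to $\mathbb Z\times\mathbb N$, and $V(x,r)\approx\min(r^3,r^2)$. So (D) holds.

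Let $T'$ be $T$ minus the points $(m,a)$, $(m,b)$. Let $f$ be a smooth function and $\omega$ a smooth vector field, both with compact support in $T'$. For large $j$ they have copies $f^j,\omega^j$ in $T_j\subset M$. We claim that
\begin{equation}\label{eq:limit}
\langle\T f^j,\omega^j\rangle_M\longrightarrow\langle\T f,\omega\rangle_T.
\end{equation}
Suppose first that $f\ge0$ and fix $\Omega\Subset T'$ containing its support. For large $j$, $H_tf^j$ dominates the Dirichlet heat flow of $f$ in $\Omega$. Points are polar in $T$, so as $\Omega\uparrow T'$ these flows increase to the heat flow on $T$. The latter has integral $\int f\ge\int H_tf^j$. It follows that $\langle H_tf^j,g^j\rangle_M\to\langle H_tf,g\rangle_T$ for all $f,g\in C_c^\infty(T')$.

By the Stone--Weierstrass theorem the same holds for $\varphi(\Delta)$ when $\varphi\in C_0[0,\infty)$. Take $\varphi(s)=s^{-1/2}(1-e^{-ts})$ and $g=\nabla^*\omega$. The remaining term satisfies $|\langle\T H_tf^j,\omega^j\rangle|\le\langle H_{2t}f^j,f^j\rangle^{1/2}\|\omega\|_2$, which tends to $0$ as $j\to\infty$ and then $t\to\infty$. This proves \eqref{eq:limit}.

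Let $I_N,J_N\subset T$ be given by $0<x_1<N$ and $2N<x_1<3N$. On functions of $x_1$, the Riesz transform of $T$ is the Hilbert transform, so $|\T1_{J_N}|\ge\pi^{-1}\log\frac32$ on $I_N$. By approximation and \eqref{eq:limit}, we can place $I_N,J_N$ (less the holes) in a tube $T_{j_N}$ with $j_N\ge2j_{N-1}$, and find $0\le f_N\le1_{J_N}$ with $\int_{I_N}|\T f_N|\,d\mu\ge cN$ on $M$. Since $\|\T f_N\|_2^2\le N$,
\begin{equation}\label{eq:lower}
\mu\{x\in I_N:|\T f_N|>c/2\}\ge c^2N/4.
\end{equation}

Let $E=\bigcup_NI_N$ and $w=\sum_{m\ge2}2^{-m}(M_\mu1_E)^{1/m}$. By the Coifman--Rochberg theorem, the weights $(M_\mu1_E)^\delta$, $0<\delta\le\frac12$, are uniformly in $A_1$. Given $1\le s<\infty$, the terms with $m<2s$ are dominated by a later one, because $M_\mu1_E\le1$. Minkowski's inequality then gives $w^s\in A_1$. So $w\in A_1\cap RH_s$ for every finite $s$.

Now $w=\frac12$ on $E$. On $J_N$, the quadratic volume growth gives $M_\mu1_E\lesssim1/N$, so $\sup_{J_N}w\to0$. By \eqref{eq:lower}, $\T$ is not of weak type $(p,p)$ with respect to $w\,d\mu$ for any $1\le p<\infty$.

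\section{Proof of the main result}

No geometric hypothesis is made here. Everything rests on two unweighted estimates, proved at the end of the section.

\begin{lemma}\label{lem:key}
Let $f\in L^\infty_c$ and $\lambda>0$. Then
\begin{equation}\label{eq:key}
\int_{\{\M f\le\lambda\}}|\T f|^q\,d\mu\le C\,\lambda^{q-1}\|f\|_1
\end{equation}
in each of the following cases:
\begin{itemize}
\item[(a)] $\M=\M_P$ and $q=2$, with an absolute constant;
\item[(b)] $\M=\M_G$, $1<q<\infty$, and $\T$ is bounded on $L^q(\mu)$.
\end{itemize}
\end{lemma}

In \cite{OSS,CJLL} the exceptional set comes from a non-local obstacle problem and is controlled through its measure. For weights one has to locate it, and this is what \eqref{eq:key} does.

\begin{proof}[Proof of Theorem \ref{th:main}]
If $\M=\M_P$, take $q=2$. If $\M=\M_G$, take $p<q<q_+$ so close to $q_+$ that $s>(q/p)'$ still holds. From now on $\sigma=(q/p)'$ and $r=1+\sigma(p-1)$. This choice can only increase $r$, so \eqref{eq:class} persists by interpolation with $L^\infty$. Put $\theta=s/\sigma>1$ and $E_k=\{2^k\le w<2^{k+1}\}$.

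Let $f\in L_c^\infty$ vanish outside $E_j$, and let $k=j+n$ with $n\ge1$. By \eqref{eq:class} and \eqref{eq:key}, for all $t,\lambda>0$,
$$
\mu(E_k\cap\{|\T f|>t\})\lesssim2^{-ns}\lambda^{-r}\|f\|_r^r+\lambda^{q-1}t^{-q}\|f\|_1.
$$
Suppose that $p=1$ or that $f$ is an indicator function, so that $\|f\|_r^r=\|f\|_1$. Since $r+q-1=(q-1)\sigma$, the choice $\lambda^{(q-1)\sigma}=2^{-ns}t^q$ gives
\begin{equation}\label{eq:off}
\mu(E_k\cap\{|\T f|>t\})\lesssim2^{-n\theta}\,t^{-p}\,\|f\|_1.
\end{equation}

(i) For indicator functions, the left side of \eqref{eq:off} is also at most $Ct^{-1}\|f\|_1$ and $Ct^{-q}\|f\|_1$, by the unweighted estimates. Taking geometric means, we bound it by $C2^{-n\theta(1-\varepsilon)}t^{-p_\pm}\|f\|_1$, where $p_-=(1-\varepsilon)p+\varepsilon$ and $p_+=(1-\varepsilon)p+\varepsilon q$. Choose $\varepsilon>0$ with $\theta(1-\varepsilon)/p_+>1/p$. The Marcinkiewicz theorem for restricted weak types \cite[Chapter V]{SW} gives
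$$
\|1_{E_k}\T1_{E_j}\|_{L^p(\mu)\to L^p(\mu)}\lesssim2^{-(k-j)(1/p+\gamma)},\qquad k>j,
$$
for some $0<\gamma\le1/p$. For $k\le j$ we use the boundedness of $\T$ on $L^p(\mu)$. Hence for any $f\in L_c^\infty$, with $f_j=f1_{E_j}$,
$$
2^{k/p}\|1_{E_k}\T f\|_p\lesssim\sum_j2^{-\gamma|k-j|}\,2^{j/p}\|f_j\|_p.
$$
Young's inequality in $\ell^p$ finishes the proof of (i).

(ii) On $E_k$ write $f=f1_{\{w\ge2^k\}}+\sum_{n\ge1}f_{k-n}$. Apply the unweighted weak type to the first term at height $t/2$. Apply \eqref{eq:off} to the others at heights $c\,2^{-\varepsilon n}t$, where $0<\varepsilon<\theta-1$ and these heights add up to $t/2$. We obtain
$$
t\,w(\{|\T f|>t\})\lesssim\sum_k2^k\sum_{j\ge k}\|f_j\|_1+\sum_k\sum_{n\ge1}2^{k-n(\theta-\varepsilon)}\|f_{k-n}\|_1\lesssim\|f\|_{L^1(w)}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:MV}]
Fix $x\in\Omega$, and let $G$ be the Green function of $\Omega$ with pole $x$, extended by zero. It is subharmonic on $M\setminus\{x\}$. For $\delta=d(x,y)$, (MV) on $B(y,\delta/4)$ and (D) give, a.e.,
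$$
G(y)\lesssim V(x,\delta)^{-1}\int_{\{\delta/2<d(x,\cdot)<2\delta\}}G\,d\mu.
$$
By Fubini's theorem and (D), $\int G|f|\,d\mu\lesssim M_\mu f(x)\int G\,d\mu$. Therefore $\M_Gf\lesssim M_\mu f$ and $\W_w(M_\mu,q_+)\subset\W_w(\M_G,q_+)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}, {\rm(a)}]
Treating $f_\pm$ separately, we may assume $f\ge0$. We may also replace $f$ by $P_\varepsilon f$ and let $\varepsilon\to0$ at the end, since this increases neither $\M_Pf$ nor $\|f\|_1$. Then $F_y=P_yf$ is smooth in $y\ge0$ with values in the domain of $\Delta$, and $\partial_y^2F=\Delta F$.

Let $\Phi$ be smooth, concave and non-decreasing, with $\Phi(a)=a$ for $a\le\lambda$ and $\Phi$ constant for $a\ge2\lambda$. Set
$$
\phi_y=\Phi(F_y),\qquad U_y=\int_0^y\phi_s\,ds,\qquad m_y=-\Phi''(F_y)\big(|\nabla F_y|^2+|\partial_yF_y|^2\big)\ge0.
$$
Then $U_y\in W^{1,2}$ and $0\le U_y\le2\lambda y$. The chain rule gives $\langle\nabla\phi_y,\nabla U_y\rangle=\langle\partial_y^2\phi_y+m_y,U_y\rangle$.

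The function $b(y)=\int(F_y-\phi_y)\,d\mu$ satisfies $0\le b\le\|f\|_1$. Since $1-\Phi'(F_y)\in W^{1,2}$, an integration by parts gives $b''(y)=\int m_y\,d\mu$. So $b$ is convex and bounded, hence non-increasing, and
$$
\int_0^Ny\,b''(y)\,dy=Nb'(N)-b(N)+b(0)\le\|f\|_1.
$$
Integrating by parts in $y$, we find
\begin{align*}
\tfrac12\|\nabla U_N\|_2^2&=\int_0^N\langle\nabla\phi_y,\nabla U_y\rangle\,dy\\
&\le\langle\partial_y\phi_N,U_N\rangle+\tfrac12\|\phi_0\|_2^2+2\lambda\int_0^Ny\,b''(y)\,dy\\
&\le\|N\Lambda P_Nf\|_2\,\|f\|_2+3\lambda\|f\|_1.
\end{align*}
The first term tends to $0$ as $N\to\infty$, by the spectral theorem. On $\{\M_Pf\le\lambda\}$ we have $U_N=\int_0^NP_yf\,dy$, so $\nabla U_N=\T(I-P_N)f$ a.e. on this set. As $\T(I-P_N)f\to\T f$ in $L^2$, \eqref{eq:key} follows.
\end{proof}

For (b) we use the classical obstacle problem for $\Delta$ \cite[Chapters II and IV]{KS}. Let $f\in L_c^\infty$, $\lambda>0$, and let $D$ be a smooth relatively compact domain containing the support of $f$. Let $z$ minimize $\int_D\frac12|\nabla z|^2-(|f|-\lambda)z$ among the non-negative elements of $W_0^{1,2}(D)$. Then $z\in W^{2,a}(D)$ for all $a<\infty$, and
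\begin{equation}\label{eq:obstacle}
|f|=g+\Delta z\ \text{ in }D,\qquad0\le g\le\lambda,\qquad g=\lambda\ \text{ on }\{z>0\}.
\end{equation}

\begin{lemma}\label{lem:obstacle}
One has $\{z>0\}\subset\{\M_Gf>\lambda\}$. If $v>0$ is smooth and $\Delta v\ge0$, then
$$
\int_Dg\,v\,d\mu\le\int|f|\,v\,d\mu,\qquad\lambda\int_{\{\M_Gf>\lambda\}}v\,d\mu\le\int|f|\,v\,d\mu.
$$
\end{lemma}

\begin{proof}
On $\Omega=\{z>0\}$ we have $z=G_\Omega(|f|-\lambda)$, which gives the inclusion. The outer normal derivative of $z$ on $\partial D$ is non-positive, so Green's formula gives $\int_Dv\,\Delta z\,d\mu\ge0$. This is the first inequality.

For any open $\Omega\subset D$, the maximum principle gives $G_\Omega(|f|-\lambda)\le z$. Hence each compact subset of $\{\M_Gf>\lambda\}$ lies in $\{z>0\}$ when $D$ is large. Since $g=\lambda$ there, the second inequality follows from the first.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}, {\rm(b)}]
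Let $K\subset\{\M_Gf\le\lambda\}$ be compact and of positive measure, and let $\omega$ be a bounded vector field vanishing outside $K$. Put
$$
\psi=\T^*\omega,\qquad h=\sup_{y>0}|P_y\psi|.
$$
Then $|\psi|\le h$ a.e. The maximal theorem for symmetric sub-Markov semigroups \cite{St} gives $h\in L^2$ and $\|h\|_{q'}\lesssim\|\omega\|_{q'}$. By duality it is enough to prove that
\begin{equation}\label{eq:dual}
\int|f|\,h\,d\mu\le\lambda^{1/q'}\|f\|_1^{1/q}\,\|h\|_{q'}.
\end{equation}

\emph{Step 1: $h$ is subharmonic on $M\setminus K$.} Let $\Psi(x,y)=P_{|y|}\psi(x)$ and $\varphi\in C_c^\infty((M\setminus K)\times\RR)$. Integrating by parts on $y>0$ and on $y<0$,
$$
\iint\Psi\,(\Delta-\partial_y^2)\varphi\,d\mu\,dy=2\langle\psi,\Lambda\varphi(\cdot,0)\rangle=2\langle\omega,\nabla\varphi(\cdot,0)\rangle=0.
$$
So $\Psi$ is harmonic on $(M\setminus K)\times\RR$. Enumerate the rationals as $(y_i)$. The subharmonic functions $\max_{i\le N}|\Psi(x,y+y_i)|$ increase to $h(x)$, which does not depend on $y$. Hence $\Delta h\le0$ on $M\setminus K$ in the sense of distributions.

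Fix a smooth relatively compact domain $U$ containing $K$ and the support of $f$. Since $h\in L^2$ and $M$ is complete, Caccioppoli's inequality gives $\nabla h\in L^2(M\setminus U)$.

\emph{Step 2: a uniform bound for $z$.} Given $\varepsilon>0$, take $\chi\in C_c^\infty(M)$ with $0\le\chi\le1$, $\chi=1$ near $\overline U$ and $|\nabla\chi|\le\varepsilon$. Let $z,g$ be as in \eqref{eq:obstacle}, for a domain $D$ containing the support of $\chi$. Testing against $z$ and $z^2$ gives
$$
\|\nabla z\|_2^2\le\int|f|\,z\,d\mu,\qquad\lambda\|z\|_2^2\le\int|f|\,z^2\,d\mu.
$$
By Lemma \ref{lem:obstacle}, $z=0$ on $K$. So $\|z\|_{L^2(U)}\le C_{U,K}\|\nabla z\|_2$, by the Poincar\'e inequality of the fixed domain $U$. Therefore $\|z\|_{W^{1,2}}$ is bounded independently of $\chi$ and $D$.

\emph{Step 3: testing $h$ against $\chi z$.} Let $\eta$ be smooth and convex, with $\eta=0$ on $[0,1]$ and $\eta'=1$ on $[2,\infty)$. Put $\eta_t(a)=t\,\eta(a/t)$. The function $\chi\eta_t(z)$ is non-negative, belongs to $W^{2,2}$, and has compact support in $M\setminus K$. By Step 1, $\int h\,\Delta(\chi\eta_t(z))\,d\mu\le0$.

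As $z\ge0$ and $\Delta z$ is bounded, the local Harnack and gradient estimates give $|\nabla z(x)|\le C(z(x)/r+r)$ for small $r$ and $x$ in the support of $\chi$. Thus $|\nabla z|^2\le Cz$ there, and $\eta_t''(z)|\nabla z|^2\le C1_{\{t<z<2t\}}$. (These constants may depend on $\chi$ and $D$.) Also $\Delta z=0$ a.e. on $\{z=0\}$. Dominated convergence as $t\to0$ yields $\int h\,\Delta(\chi z)\,d\mu\le0$. We expand and integrate the term $hz\,\Delta\chi$ by parts:
$$
\int\chi\,h\,\Delta z\,d\mu\le\int\nabla\chi\cdot(h\nabla z-z\nabla h)\,d\mu\le C\varepsilon.
$$
By Steps 1 and 2, this $C$ does not depend on $\varepsilon$. Hence $\int|f|h\,d\mu\le\int_Dgh\,d\mu+C\varepsilon$. Lemma \ref{lem:obstacle} with $v=1$ gives $\|g\|_{L^q(D)}^q\le\lambda^{q-1}\|f\|_1$, and \eqref{eq:dual} follows.
\end{proof}

\section{Proof of Theorem \ref{th:range}}

We now assume (D) and (UE). If $\T$ is bounded on $L^p(w)$ with $p>r_w$, then \eqref{eq:G} holds with $q=p$. Indeed $\nabla H_t=\T\Lambda H_t$, and $|\sqrt t\Lambda H_tf|\lesssim M_\mu f$ by the Gaussian bounds for $\partial_tp_t$. This proves the negative assertion and $\tilde q_+\ge q_+\ge2$. The equality $q_+=\tilde q_+$ is then trivial if $\tilde q_+=2$, and otherwise follows from the positive assertion with $w=1$.

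Fix $2r_w<p<q$ such that \eqref{eq:G} holds. Then $p>2$ and $w\in A_{p/2}$. We shall prove that $\T$ is bounded on $L^{p_0}(w)$ for $r_w<p_0<p$, which suffices.

We first localize \eqref{eq:G}. Let $\mathcal F$ be the class of even Schwartz functions whose Fourier transform is supported in $[-1,1]$. For $\kappa\in\mathcal F$, the kernel of $\kappa(r\Lambda)$ vanishes when $d(x,y)>r$ and is bounded by $C/V(y,r)$. This is a standard consequence of finite propagation speed and (UE); see \cite[Lemma 3.5]{HLMMY}. The same is true of $r^2\Delta\kappa(r\Lambda)$.

From $\phi=H_{r^2}\phi+\int_0^{r^2}H_t\Delta\phi\,dt$ and \eqref{eq:G} we get
$$
\|\nabla\phi\|_{L^q(w)}\lesssim r^{-1}\|\phi\|_{L^q(w)}+r\|\Delta\phi\|_{L^q(w)}.
$$
For a ball $B$ of radius $r$, apply this to $\phi=\kappa(r\Lambda)(g1_{2B})$. It follows that
\begin{equation}\label{eq:loc1}
\Big(\frac1{w(B)}\int_B|\nabla\kappa(r\Lambda)g|^q\,w\,d\mu\Big)^{1/q}\lesssim\frac1r\ \aver{2B}|g|\,d\mu.
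\end{equation}
Fix $\theta\in\mathcal F$ with $\theta\ge0$ and $\theta(0)=1$, and let $\kappa(s)=s^{-2}(\theta(s/2)-\theta(s))$, which belongs to $\mathcal F$. For $v$ in the domain of $\Delta$ and $r_i=2^{-i}r$,
\begin{equation}\label{eq:tele}
\nabla v=\nabla\theta(r\Lambda)v+\sum_{i\ge0}r_i^2\,\nabla\kappa(r_i\Lambda)\Delta v\qquad\text{in }L^2.
\end{equation}
Covering $B$ by boundedly overlapping balls of radius $r_i$ centered in $B$, we deduce from \eqref{eq:loc1} that
\begin{equation}\label{eq:loc2}
\Big(\frac1{w(B)}\int_B|\nabla v|^q\,w\,d\mu\Big)^{1/q}\lesssim r^{-1}\|v\|_{L^\infty(3B)}+r\|\Delta v\|_{L^\infty(3B)}.
\end{equation}

By \cite[Theorem 4.1]{HK} there are finitely many systems of dyadic cubes with the following properties. A cube $Q$ of generation $k$ has side $\ell(Q)=\delta^k$, and it contains and is contained in balls of radii comparable to $\ell(Q)$. Every ball lies in a cube, from one of the systems, whose side is comparable to its radius. Cubes of different generations are regarded as distinct, and $Q\subset Q'$ includes the condition $\ell(Q)\le\ell(Q')$.

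In the spirit of \cite{FJ}, an \emph{atomic sum} is a finite sum $u=\sum_Q\phi_Q$ over the cubes of one system, together with numbers $c_Q\ge0$, such that
$$
|\phi_Q|\le c_Q\,\ell(Q),\qquad|\Delta\phi_Q|\le\frac{c_Q}{\ell(Q)},\qquad d(\operatorname{supp}\phi_Q,M\setminus Q)\ge\varepsilon_0\,\ell(Q).
$$
Here $\varepsilon_0>0$ is a fixed small constant. Elliptic regularity gives $u\in C^1_c$. We put $\Sq u=(\sum_Qc_Q^21_Q)^{1/2}$. By \eqref{eq:loc2},
\begin{equation}\label{eq:atom}
\|\nabla\phi_Q\|_{L^p(w)}\lesssim c_Q\,w(Q)^{1/p}.
\end{equation}
If $Q\subset Q'$, then $|\langle\phi_Q,\Delta\phi_{Q'}\rangle|\le c_Qc_{Q'}\,\mu(Q)\,\ell(Q)/\ell(Q')$. Summing, and applying Schur's test along the cubes containing a given point, we obtain
\begin{equation}\label{eq:L2}
\|\nabla u\|_2\lesssim\|\Sq u\|_2.
\end{equation}

\begin{propo}\label{prop}
There is a constant $A$ such that $\|\nabla u\|_{L^p(w)}\le A\,w(Q_0)^{1/p}$ for every cube $Q_0$ and every atomic sum over subcubes of $Q_0$ with $\Sq u\le1$.
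\end{propo}

\begin{proof}[Proof of Theorem \ref{th:range}]
Let $u$ be an atomic sum and $s_Q=(\sum_{Q'\supset Q}c_{Q'}^2)^{1/2}$. Let $u_l$ collect the terms with $2^{l-1}<s_Q\le2^l$. Then $\Sq u_l\le2^l$, and the cubes of $u_l$ lie in $O_l=\{\Sq u>2^{l-1}\}$. Proposition \ref{prop}, applied to the maximal ones, gives $\|\nabla u_l\|_{L^p(w)}\le A2^lw(O_l)^{1/p}$. Hence
$$
w(\{|\nabla u|>2^m\})\le w(O_{m+1})+2^{-mp}\Big(\sum_{l\le m}A\,2^lw(O_l)^{1/p}\Big)^p.
$$
Multiply by $2^{mp_0}$ and sum over $m$. Since $p_0<p$, Young's inequality yields
\begin{equation}\label{eq:sq}
\|\nabla u\|_{L^{p_0}(w)}\lesssim\|\Sq u\|_{L^{p_0}(w)}.
\end{equation}

Now let $f\in L_c^\infty$ and $F_t=t^2\Delta H_{t^2}f$. By the spectral theorem, $\T f=c\int_0^\infty\nabla\theta(t\Lambda)F_t\,dt$ as an improper integral in $L^2$. For each $k$, partition $M$ into sets $U_{k,i}$ with $B(x_{k,i},2^{k-1})\subset U_{k,i}\subset B(x_{k,i},2^k)$. Set
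$$
\phi_{k,i}=c\int_{2^{k-1}}^{2^k}\theta(t\Lambda)(1_{U_{k,i}}F_t)\,dt,\qquad b_{k,i}=\int_{2^{k-1}}^{2^k}\ \aver{U_{k,i}}|F_t|\,d\mu\,\frac{dt}t.
$$
Then $|\phi_{k,i}|\lesssim2^kb_{k,i}$ and $|\Delta\phi_{k,i}|\lesssim2^{-k}b_{k,i}$, and $\phi_{k,i}$ is supported in $\overline B(x_{k,i},2^{k+1})$. Assign it to a cube of side comparable to $2^k$ containing $B(x_{k,i},2^{k+2})$. Each cube is used a bounded number of times. So every finite sum of the $\phi_{k,i}$ splits into atomic sums $u$, one for each system, with
$$
\Sq u\lesssim\Big(\int_0^\infty(M_\mu F_t)^2\,\frac{dt}t\Big)^{1/2}.
$$
Since $w\in A_{p_0}$, the right side has $L^{p_0}(w)$ norm at most $C\|f\|_{L^{p_0}(w)}$. This combines the weighted Fefferman--Stein vector-valued inequality with the bound
$$
\Big\|\Big(\int_0^\infty|F_t|^2\,\frac{dt}t\Big)^{1/2}\Big\|_{L^{p_0}(w)}\lesssim\|f\|_{L^{p_0}(w)},
$$
valid under (D) and (UE) for all $w\in A_{p_0}$ \cite{BD}. The gradients of suitable finite sums converge to $\T f$ in $L^2$, so \eqref{eq:sq} and Fatou's lemma complete the proof.
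\end{proof}

To prove the proposition we halve the square function and show that the gradients of the two halves are large on almost disjoint sets. The resulting gain $2^{1/p-1/2}$ is of the kind exploited by Christ and Kiselev \cite{CK}.

\begin{proof}[Proof of Proposition \ref{prop}]
Allow only the generations $|k|\le N$, and let $A$ be the best constant. It is finite by \eqref{eq:atom}. We may assume $A\ge1$, and we bound it independently of $N$. Write $\|g\|=w(Q_0)^{-1/p}\|g\|_{L^p(w)}$.

\emph{Step 1: splitting.} Let $S$ run over the maximal subcubes of $Q_0$ with $\sum_{Q\supset S}c_Q^2>\frac12$. Write $u=u'+u^0+u''$, where $u^0=\sum_S\phi_S$, $u''=\sum_S\sum_{Q\subsetneq S}\phi_Q$, and $u'$ contains the other terms. Both $\Sq u'$ and $\Sq u''$ are at most $2^{-1/2}$. With \eqref{eq:atom}, this gives
\begin{equation}\label{eq:halves}
\|\nabla u'\|\le2^{-1/2}A,\qquad\|\nabla u''\|\le2^{-1/2}A,\qquad\|\nabla u^0\|\lesssim1.
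\end{equation}
Define $\rho(x)=d(x,M\setminus S)$ for $x\in S$, and $\rho=0$ outside $\bigcup S$. This function is $1$-Lipschitz, and $\rho\lesssim\ell(S)$ on $S$. Each term $\phi_Q$ of $u''$ is supported in $\{\rho\ge\varepsilon_0\ell(Q)\}$. Summing geometric series, we find that
\begin{itemize}
\item every partial sum of $u''$ is bounded by $C\rho$, and $\nabla u''=0$ on $\{\rho=0\}$;
\item $|\Delta u'|\lesssim1/\rho$ on $\{\rho>0\}$.
\end{itemize}
Put
$$
a(x,r)=\Big(\aver{B(x,r)}|\nabla u'|^2\,d\mu\Big)^{1/2},\qquad a^*=M_\mu(|\nabla u'|^2)^{1/2}.
$$
As $w\in A_{p/2}$, we have $\|a^*\|\lesssim A$. Let $K,L\ge1$ be constants to be chosen. Let $Z$ be the set of $x$ such that $r\,a(x,r)>L\rho(x)$ for some $0<r\le\rho(x)$, and let $Y=\{\rho>0\}\setminus Z$.

\emph{Step 2: $\nabla u''$ is small on $Z$.} We claim that if $B=B(x,r)$ and $r\le5\rho(x)$, then
\begin{equation}\label{eq:ball}
\Big(\frac1{w(B)}\int_B|\nabla u''|^p\,w\,d\mu\Big)^{1/p}\lesssim A+\frac{\rho(x)}r.
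\end{equation}
The terms with $\ell(Q)\le r$ and $Q\cap B\ne\emptyset$ lie in a bounded number of cubes of side comparable to $r$. By the definition of $A$, they contribute at most $CA$. On $3B$, the sum of the terms with $\ell(Q)>r$ is bounded by $C\rho(x)$, and its Laplacian by $C/r$. So \eqref{eq:ball} follows from \eqref{eq:loc2}.

Vitali's lemma gives disjoint balls $B_i=B(x_i,r_i)\subset Q_0$ with $r_i\le\rho(x_i)$, $Z\subset\bigcup5B_i$, and $a^*>L\rho(x_i)/r_i\ge L$ on $B_i$. By \eqref{eq:ball} and the doubling of $w$,
$$
\int_Z|\nabla u''|^pw\,d\mu\lesssim A^p\,w(Q_0\cap\{a^*>L\})+L^{-p}\int(a^*)^pw\,d\mu.
$$
By \eqref{eq:L2} and the weak type of $M_\mu$, we have $\mu(\{a^*>L\})\lesssim L^{-2}\mu(Q_0)$. Since $w\in A_\infty$, there is $\gamma>0$ such that
\begin{equation}\label{eq:Z}
\|1_Z\nabla u''\|\lesssim L^{-\gamma}A.
\end{equation}

\emph{Step 3: $\nabla u'$ is small on $Y$.} For $k\in\mathbb Z$ let
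$$
Y_k=\{x\in Y:8\cdot2^k\le\rho(x)<16\cdot2^k\},\qquad\Omega_k=\{6\cdot2^k\le\rho\le18\cdot2^k\}.
$$
The sets $\Omega_k$ lie in $Q_0$ and have bounded overlap. We have no control on the oscillation of $u'$, so we replace it by
$$
v_k=K2^k\big(e^{\mathrm iu'/(K2^k)}-1\big).
$$
This function satisfies
$$
|v_k|\le2K2^k,\qquad|\nabla v_k|=|\nabla u'|,\qquad|\Delta v_k|\le|\Delta u'|+\frac{|\nabla u'|^2}{K2^k}.
$$
For each $j\le k$, cover $Y_k$ by boundedly overlapping balls $B=B(x,2^j)$ with $x\in Y_k$. Then $2B\subset\Omega_k$. Since $x\notin Z$, for every $y\in B$,
\begin{equation}\label{eq:lap}
\aver{2B}|\Delta v_k|\,d\mu\lesssim2^{-k}\Big(1+K^{-1}\min\big(a^*(y),L2^{k-j}\big)^2\Big).
\end{equation}
Let $0\le h\in L^{p'}(w)$ and $h^*=M_w(h^{q'})^{1/q'}$, where $M_w$ is the maximal operator of the doubling measure $w\,d\mu$. By H\"older's inequality and \eqref{eq:loc1},
$$
\int_B|\nabla\kappa(2^j\Lambda)g|\,h\,w\,d\mu\lesssim2^{-j}\Big(\aver{2B}|g|\,d\mu\Big)\int_Bh^*w\,d\mu,
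$$
and likewise for $\theta$. Apply \eqref{eq:tele} to $v_k$ with $r=2^k$, use \eqref{eq:lap}, and put $m=k-j$:
\begin{align*}
\int_{Y_k}|\nabla u'|\,h\,w\,d\mu&\lesssim\int_{\Omega_k}\Big(K+\frac1K\sum_{m\ge0}2^{-m}\min(a^*,L2^m)^2\Big)h^*w\,d\mu\\
&\lesssim\int_{\Omega_k}\Big(K+\frac LK\,a^*\Big)h^*w\,d\mu.
\end{align*}
In the last line we split the sum at $L2^m=a^*$. Since $q'<p'$, we have $\|h^*\|_{L^{p'}(w)}\lesssim\|h\|_{L^{p'}(w)}$. Summing over $k$ and using duality,
\begin{equation}\label{eq:Y}
\|1_Y\nabla u'\|\lesssim K+\frac LK\,A.
\end{equation}

\emph{Step 4: absorption.} Pointwise,
$$
|\nabla(u'+u'')|\le\big(1_{M\setminus Y}|\nabla u'|+1_Y|\nabla u''|\big)+1_Y|\nabla u'|+1_Z|\nabla u''|.
$$
The two functions in parentheses live on disjoint sets, so by \eqref{eq:halves} their sum has norm at most $2^{1/p-1/2}A$. Using \eqref{eq:Z} and \eqref{eq:Y}, and taking the supremum over $u$ and $Q_0$, we arrive at
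$$
A\le\Big(2^{1/p-1/2}+CL^{-\gamma}+C\,\frac LK\Big)A+CK.
$$
Here $C$ is independent of $K$, $L$ and $N$. Since $p>2$, choosing first $L$ and then $K$ large makes the coefficient of $A$ smaller than $1$.
\end{proof}

\section{Commutators}

For $b\in{\rm BMO}(M,\mu)$, let $\T_b^1=[b,\T]$ and $\T_b^k=[b,\T_b^{k-1}]$. The commutator theorem of \cite{AM4} also holds without (UE).

\begin{theor}
Assume {\rm(D)} and {\rm(MV)}. Let $1<p<q_+$ and $w\in A_p\cap RH_{(q_+/p)'}$. Then $\T_b^k$ is bounded on $L^p(w)$ for each $k\ge1$.
\end{theor}

\begin{proof}
We use the conjugation method of \cite{ABKP}. By truncation we may assume that $b$ is bounded and $\|b\|_{\rm BMO}\le1$, provided the estimate is uniform. Let $\sigma=(q_+/p)'$ and $r=1+\sigma(p-1)$, so that $w^\sigma\in A_r$. By the John--Nirenberg and reverse H\"older inequalities, the weights $(w\,e^{pb\operatorname{Re}\zeta})^\sigma$ are uniformly in $A_r$ for $|\zeta|\le\varepsilon$, with $\varepsilon$ independent of $b$. The constant in Corollary \ref{cor:MV} depends on the weight only through this $A_r$ bound. Hence the operators $e^{\zeta b}\T e^{-\zeta b}$ are uniformly bounded on $L^p(w)$. Their $k$-th derivative at $\zeta=0$ is $\T_b^k$, and Cauchy's formula gives the result.
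\end{proof}

\end{document}
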